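\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{assumption}[equation]{Assumption}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\bdy}{\partial}
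\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\lc}{\mathsf{c}}
\newcommand{\refthm}[1]{Theorem~\ref{Thm:#1}}
\newcommand{\reflem}[1]{Lemma~\ref{Lem:#1}}
\newcommand{\refprop}[1]{Proposition~\ref{Prop:#1}}
\newcommand{\refcor}[1]{Corollary~\ref{Cor:#1}}
\newcommand{\refsec}[1]{Section~\ref{Sec:#1}}

\title[Sharp bounds for surfaces]{Sharp bounds for surfaces in alternating link complements and hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Purcell and Tsvietkova bounded the number of essential surfaces of Euler characteristic $-k$ in an alternating link complement by a polynomial of degree $80k^2$ in the crossing number. Lackenby and Tsvietkova then obtained degree $O(k)$, in terms of volume, for $\pi_1$-injective surfaces in any hyperbolic 3-manifold. We show that the correct degree is exactly $k$. More precisely, an orientable hyperbolic 3-manifold of volume $V$ contains at most $\binom{\lceil CV\rceil+k}{k}$ essential surfaces of Euler characteristic at least $-k$, up to isotopy, where $C$ is universal. The surfaces may have boundary, and need not be connected, orientable or $\pi_1$-injective. Apart from the value of $C$, the bound is optimal for every $k$ and all large $V$, already for connected surfaces in alternating link complements.
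\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

A hyperbolic 3-manifold of finite volume contains only finitely many isotopy classes of essential surfaces of a given Euler characteristic. One would like to know how this number depends on the surface and on the manifold. Hass, Thompson and Tsvietkova found the first bounds that are polynomial in the complexity of the manifold, for closed surfaces and spanning surfaces in alternating link complements~\cite{HTT1,HTT2}. Purcell and Tsvietkova extended these to surfaces of all topological types and boundary slopes. For a prime alternating diagram with $n$ crossings and a connected surface of Euler characteristic $-k$, their bound is
\begin{equation}\label{Eqn:PT}
(6n)^{80k^2}\,2^{4k+2};
\end{equation}
see \cite[Theorem~6.4]{PT}. They also point out that no sharp bound was known, or even conjectured, for connected surfaces in any setting.

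The strongest general result so far is due to Lackenby and Tsvietkova~\cite{LT}. They show that a hyperbolic 3-manifold $M$ contains at most
\begin{equation}\label{Eqn:LT}
(c_1\vol(M))^{c_2k}
\end{equation}
orientable essential surfaces with $\chi\geq -k$, for universal constants $c_1,c_2$. Their result extends to non-orientable surfaces that are $\pi_1$-injective and boundary-$\pi_1$-injective.

In this paper we determine the order of growth in both parameters at once.

\subsection{Main results}

We use the topological definition of an essential surface, as in~\cite{PT}. It is recalled in \refsec{Prelim}, and includes one-sided surfaces that are not $\pi_1$-injective.

\begin{named}{\refthm{Main}}
There is an integer $C$ with the following property. Let $M$ be an orientable hyperbolic 3-manifold of finite volume, closed or cusped, and let $k\geq1$. The number of isotopy classes of essential surfaces $S$ in $M$ with $\chi(S)\geq-k$ is at most
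\[ \binom{\lceil C\vol(M)\rceil+k}{k}. \]
The surfaces may be closed or have boundary, and need not be connected or orientable.
\end{named}

For fixed $k$ this is a polynomial of degree $k$ in the volume. For fixed $M$ it is a polynomial in $k$ whose degree is linear in the volume, whereas \eqref{Eqn:LT} is exponential in $k$. For alternating links we obtain the following replacement for \eqref{Eqn:PT}.

\begin{named}{\refthm{Alternating}}
Let $L$ have a prime alternating diagram with $n$ crossings and $\tau$ twist regions, and suppose $L$ is not a $(2,q)$-torus link. The number of isotopy classes of essential surfaces with $\chi\geq-k$ in the exterior of $L$ is at most
\[ \binom{11C\tau+k}{k}\;\leq\;(11Cn+1)^k. \]
\end{named}

Bounds of the same form hold for Dehn fillings, and for orientable surfaces in virtual alternating link complements; see \refsec{Links}. In the other direction we prove:

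\begin{named}{\refthm{Lower}}
For every $n\geq250$ there is a hyperbolic link, with a prime alternating diagram of at most $n$ crossings, whose exterior contains:
\begin{enumerate}
\item for every $k\geq1$, at least $\binom{\lfloor n/250\rfloor+k}{k}$ non-isotopic connected orientable essential surfaces with $\chi\geq-k$;
\item for every $1\leq k\leq n/6$, at least $(n/6k)^k$ non-isotopic connected planar essential surfaces with $\chi=-k$.
\end{enumerate}
\end{named}

\subsection{Comparison to other results}

For closed surfaces of genus $g$, the bounds in~\cite{HTT1} are $C_gn^{40g^2}$ in general and $12n^3$ for $g=2$. \refthm{Alternating} gives degree $2g-2$. Dunfield, Garoufalidis and Rubinstein~\cite{DGR} proved that, for a wide class of manifolds, the count of closed, possibly disconnected surfaces is eventually a quasi-polynomial in $k$. That quasi-polynomial depends on the manifold, while our bound depends only on the volume.

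The outline of our upper bound comes from Lackenby and Tsvietkova~\cite{LT}. They triangulate the thick part, bound the area of a minimal surface by Gauss--Bonnet, deduce that there are $O(k)$ normal disks, and count normal coordinates. Their overview already gives a binomial estimate for the thick part, of degree a large multiple of $k$ in the volume. We add three things.

First, a least weight surface meets the thick part in at most $k$ components. Each costs only one factor of the volume, and this gives the degree $k$. Second, the ways to join these components through the thin part are described by $O(\vol(M))$ integers, which gives polynomial growth in $k$. Third, we prove the area bound for all essential surfaces, $\pi_1$-injective or not, by a doubling argument. To pass from area to weight we use averaging in the style of Federer and Fleming~\cite{FF}, in place of curvature estimates.

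The lower bounds use tubing along a link, a construction that goes back to Menasco~\cite{Menasco} and Oertel~\cite{Oertel}, together with the Thurston norm and a result of McMullen~\cite{McMullen}.

\subsection{How good are these bounds?}

The links of \refthm{Lower} have volume less than $11n$. So Theorems~\ref{Thm:Main} and~\ref{Thm:Alternating} are optimal except for the value of $C$, whatever the relative size of $k$ and the volume. In particular, for fixed $k$, the largest number of connected essential surfaces with $\chi=-k$ in a hyperbolic alternating link complement with at most $n$ crossings has order exactly $n^k$.

We do not estimate $C$, and the value given by the proof is very large. For small $n$ and $k$, the explicit bound \eqref{Eqn:PT} may be numerically better. Also, our examples are links of many components and surfaces with boundary. We do not determine the optimal degree for knots, or for each topological type of surface separately.

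\subsection{Organisation}

\refsec{Prelim} contains definitions, a description of surfaces in the thin part, and a triangulation of the thick part. In \refsec{Area} we bound area and weight. In \refsec{Counting} we restrict how a least weight surface meets the two parts, and in \refsec{Count} we prove \refthm{Main}. Applications to links and Dehn fillings are in \refsec{Links}, and the lower bounds in \refsec{Lower}. The doubling argument is given in the Appendix.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Essential surfaces}

\begin{assumption}
The manifold $M$ is complete, orientable and hyperbolic, of finite volume. We write $\Mbar$ for the compact manifold obtained by truncating its cusps, if any. Surfaces are compact and properly embedded, and isotopies are ambient. A constant is \emph{universal} if it does not depend on $M$, on $k$, or on the surface.
\end{assumption}

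A surface $S$ with no sphere components is \emph{incompressible} if, for every embedded disk $\Delta$ with $\Delta\cap S=\bdy\Delta$, the curve $\bdy\Delta$ bounds a disk in $S$. It is \emph{boundary incompressible} if, for every embedded disk whose boundary consists of an arc $\alpha=\Delta\cap S$ and an arc in the boundary of the manifold, $\alpha$ cuts off a disk from $S$. It is \emph{essential} if it has both properties and no component is a disk or boundary parallel. Components of an incompressible surface are incompressible, by an innermost disk argument.

We use the following standard consequences of hyperbolicity. The manifold $\Mbar$ is irreducible with incompressible boundary, and contains no projective plane, Klein bottle or M\"obius band. Every incompressible torus, and every annulus with essential boundary curves, is boundary parallel. Hence each component of an essential surface has $\chi<0$. Finally, the complement in $M$ of finitely many disjoint simple closed geodesics is again hyperbolic of finite volume~\cite{Kojima,Agol}.

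\begin{lemma}\label{Lem:Swap}
Let $G$ be an incompressible surface in an irreducible 3-manifold. Let $G'$ be an embedded surface obtained by replacing disjoint disks in the interior of $G$ by disks with the same boundaries. Then $G'$ is isotopic to $G$ relative to the boundary.
\end{lemma}

\begin{proof}
Take a circle of intersection of new and old disks that is innermost on a new disk, allowing the boundary circle. It bounds a subdisk of the new disk and a subdisk of an old one, and together these bound a ball. The interior of the ball misses $G$, since a ball contains no closed incompressible surface. Isotope $G$ across the ball and repeat.
\end{proof}

\subsection{Surfaces in solid tori and thickened tori}

The following classification is due to Rubinstein~\cite{Rubinstein} and Przytycki~\cite[Theorem~2.3 and Corollary~2.5]{Przytycki}. A proof is given in \cite[Sections~8.1 and~10]{PT}.

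\begin{theorem}\label{Thm:Tori}
A connected incompressible surface in a solid torus or in $T^2\times I$ is a disk, a boundary parallel annulus with essential boundary curves, a vertical annulus or boundary parallel torus in $T^2\times I$, or a one-sided surface $Z$.

In a solid torus, $Z$ has a single boundary curve, which is essential and determines $Z$ up to isotopy. In $T^2\times I$, the surface $Z$ has one essential boundary curve on each torus and is a stack of punctured M\"obius bands. In particular, it has a boundary compressing disk towards either torus that meets $Z$ in a non-separating arc.
\end{theorem}

Let $V$ be a solid torus with $\bdy_0V=\bdy V$, or $T^2\times[0,1]$ with $\bdy_0V=T^2\times\{0\}$. In both cases the boundary map $H_2(V,\bdy V;\ZZ/2)\to H_1(\bdy_0V;\ZZ/2)$ is injective. A one-sided $Z$ contains a loop that has odd intersection number with $Z$. Hence $Z$ meets every other surface with a single boundary curve on $\bdy_0V$ of the same slope. Thus $Z$ cannot be disjoint from a second one-sided incompressible surface, a vertical annulus or a meridian disk. In a solid torus, $\bdy Z$ is congruent to the meridian mod $2$, so it is not a longitude.

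\begin{definition}
A surface in $V$ is \emph{standard} if it is incompressible, each component meets $\bdy_0V$, and, when $V=T^2\times I$, no component is one-sided.
\end{definition}

Each boundary parallel annulus of a standard surface cuts off a product region. This region meets $\bdy_0V$ in an annulus, which we call the \emph{base}. If there are two choices, which happens only for longitudes of a solid torus, take the region that misses a fixed point of $\bdy V$ lying off the surface. The product regions are then nested or disjoint. By the previous paragraph, they contain only boundary parallel disks and annuli.

The essential curves of the surface on $\bdy_0V$ are parallel, so they are cyclically ordered; fix a direction. Label such a curve $\la$ if a base begins there, $\lb$ if a base ends there, and $\lc$ otherwise. No curve labelled $\lc$ lies in a base.

\begin{lemma}\label{Lem:Labels}
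A standard surface is determined, up to isotopy fixing $\bdy_0V$, by its curves on $\bdy_0V$ and their labels.
\end{lemma}

\begin{proof}
Since bases are nested or disjoint, the labels $\la$ and $\lb$ determine them, in the same way as brackets. In $T^2\times I$, the curves labelled $\lc$ bound vertical annuli. In a solid torus, either they are meridians and bound disks, or there is at most one and it bounds a one-sided surface.

By \refthm{Tori}, the vertical annuli or the one-sided surface are determined up to a homeomorphism of $V$ that is the identity on $\bdy_0V$. Every such homeomorphism is isotopic to the identity relative to $\bdy_0V$. By shrinking the product regions, we make the boundary parallel annuli nested push-offs of their bases. The disks are then determined by \reflem{Swap}.
\end{proof}

\begin{lemma}\label{Lem:Collar}
Let $S\subset\Mbar$ be essential. Let $V$ be a collar of a component of $\bdy\Mbar$, with inner torus $\bdy_0V$. If $S\cap V$ is incompressible in $V$, then it is standard.
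\end{lemma}

\begin{proof}
A component missing $\bdy_0V$ would be a component of $S$ with $\chi\geq0$. Suppose some component $Z$ is one-sided. Then all the others are disks or annuli parallel into $\bdy_0V$. Take a boundary compressing disk for $Z$ towards $\bdy\Mbar$ along a non-separating arc. After shrinking the product regions of the other components, the disk misses them. It is then a boundary compressing disk for $S$, a contradiction.
\end{proof}

\subsection{Triangulating the thick part}

Triangulations with $O(\vol(M))$ simplices go back to J{\o}rgensen and Thurston~\cite{ThurstonNotes}. Lackenby and Tsvietkova prove a stronger form of the next lemma, building on work of Breslin~\cite{LT,Breslin}, and our choice of thick part is theirs. We need no control on the shapes of simplices, so a short proof is available.

\begin{lemma}\label{Lem:Triangulation}
There are a universal constant $\rho>0$ and a universal integer $D$ such that every $M$ contains a compact submanifold $N$, with a simplicial triangulation $\calT$, satisfying the following.
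\begin{enumerate}
\item Each component of $M-N$ is isotopic to a cusp neighborhood or to a tube about a simple closed geodesic.
\item Balls of radius $100\rho$ centered within $10\rho$ of $N$ are embedded.
\item The edges of $\calT$ are geodesic, of length at most $2\rho$, and each ball of radius $\rho$ meets at most $D$ simplices.
\item The total number $t$ of simplices is at most $D\vol(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a Margulis constant $\mu$ and put $\rho=\mu/1000$. Let $\ell(x)$ be the length of the shortest essential loop at $x$; this is a $2$-Lipschitz function. Consider those components $W$ of $\{\ell\leq\mu/2\}$ on which $\ell$ takes a value at most $\mu/4$. Each is a horospherical cusp or a round tube of radius at least $\mu/8$, and $\ell>\mu/4$ outside them. Their lifts to $\HH^3$ are convex and pairwise at least $\mu/2$ apart.

We first make these sets polyhedral. Choose a maximal $\delta$-separated subset of each $\bdy W$, and lift it. For each lift $\widetilde W$, let $\widetilde U$ be the intersection of the half-spaces that contain $\widetilde W$ and are tangent to it at the chosen points. At each boundary point, $\widetilde W$ contains a tangent ball of radius $\mu/8$, so supporting planes at nearby points are uniformly close. Hence, for a universal $\delta$, the convex set $\widetilde U$ contains no point at distance $\rho$ from $\widetilde W$. It therefore lies in the $\rho$-neighborhood of $\widetilde W$.

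A point $z$ on the tangent plane at $y$ satisfies
\[ \sinh\bigl(r+d(z,\widetilde W)\bigr)\geq\sinh r\,\cosh d(z,y)
\qquad\text{or}\qquad e^{d(z,\widetilde W)}=\cosh d(z,y), \]
for a tube of radius $r$ or a horoball respectively. So each face of $\widetilde U$ lies within a universal distance of its point $y$, and a ball of radius $\rho$ meets boundedly many faces. By convexity, $\bdy\widetilde U$ is a radial graph over $\bdy\widetilde W$. Thus $\widetilde U$ descends to a set isotopic to $W$. Let $N$ be the closure of the complement of these sets. Then (1) and (2) hold.

Now take a maximal $\rho$-separated subset of the $10\rho$-neighborhood of $N$. It has $O(\vol(M))$ points. Those of its Voronoi cells that meet $N$ are convex polyhedra, each contained in a ball of radius $\rho$. Each has boundedly many faces and neighbors.

Let $\sigma$ be one of these polyhedra, or a face of one, of any dimension. Cut $\sigma$ by the planes of all faces of the sets $\widetilde U$ that meet one of the polyhedra containing $\sigma$. This uses boundedly many planes, and a face of $\sigma$ is cut by every plane that cuts $\sigma$. So the boundary of each convex piece is a union of pieces, and $N$ is a union of pieces. Triangulate the pieces in $N$ by coning from interior points, in order of dimension. Each Voronoi cell contains boundedly many simplices, which gives (3) and (4).
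\end{proof}

We fix $N$ and $\calT$, and let $G$ be the closed $10\rho$-neighborhood of $N$. We truncate the cusps well beyond $G$, and let $U$ be the closure of $\Mbar-N$. Each component of $U$ is a solid torus or a collar of a component of $\bdy\Mbar$. The \emph{weight} $w(S)$ of a surface $S\subset\Mbar$ in general position is its number of intersections with the edges of $\calT$, including those in $\bdy N$.

\section{Area and weight}\label{Sec:Area}

In this section we isotope an essential surface so that its weight is linear in its Euler characteristic. The analytic input is the following part of \cite[Theorem~1]{MSY}.

\begin{theorem}[Meeks--Simon--Yau]\label{Thm:MSY}
Let $F$ be a closed surface, not necessarily connected or orientable, in a closed orientable Riemannian 3-manifold. Suppose that the infimum of area in the isotopy class of $F$ is positive. Then there are surfaces isotopic to $F$ whose area measures converge weakly to $\sum n_j\Gamma_j$, where the $\Gamma_j$ are disjoint closed embedded minimal surfaces and the $n_j$ are positive integers. If $g_j$ is the orientable or non-orientable genus of $\Gamma_j$, then
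\[ \sum_{\Gamma_j\text{ one-sided}}\tfrac12n_j(g_j-1)+\sum_{\Gamma_j\text{ two-sided}}n_jg_j\;\leq\;\operatorname{genus}(F). \]
\end{theorem}

In particular,
\begin{equation}\label{Eqn:MSY}
-\sum n_j\chi(\Gamma_j)\leq2\dim H_1(F;\ZZ/2).
\end{equation}

For cusped $M$ we will apply this in the double of $\Mbar$. An isotopy of the double need not respect its two halves, so we need the following result, which is proved in the Appendix.

\begin{proposition}\label{Prop:Double}
Let $S\subset\Mbar$ be essential, and let $F$ be its double in the double $Q$ of $\Mbar$. Let $\Sigma$ be isotopic to $F$ in $Q$, and let $\calN$ be a neighborhood of $\bdy\Mbar$ in $Q$. Then $S$ is isotopic in $\Mbar$ to a surface contained in $\Sigma\cup\calN$.
\end{proposition}

\begin{lemma}\label{Lem:Area}
An essential surface $S$ with $\chi(S)\geq-k$ can be isotoped so that $\area(S\cap G)\leq80k$.
\end{lemma}

\begin{proof}
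If $M$ is closed, put $Q=M$ and $F=S$. Otherwise, each boundary torus of $\Mbar$ has a collar $T^2\times[0,3]$, disjoint from $G$, with metric $du^2+e^{-2u}g_0$ and $g_0$ flat. Replace $e^{-u}$ by a smooth positive convex function $f$ that equals $e^{-u}$ for $u\leq1$ and is constant for $u\geq2$. The sectional curvatures in the collar lie between $-f''/f$ and $-(f'/f)^2$. So the double $Q$ has a smooth metric of non-positive curvature, which is hyperbolic near $G$. Let $F$ be the double of $S$.

Each component of $F$ has $\chi<0$, so $\dim H_1(F;\ZZ/2)\leq3|\chi(F)|\leq6k$. By the Gauss equation and Gauss--Bonnet, a closed minimal surface $\Gamma\subset Q$ satisfies $\area(\Gamma\cap G)\leq-2\pi\chi(\Gamma)$. Thus the limit measure in \refthm{MSY} gives $G$ mass at most $24\pi k$, by \eqref{Eqn:MSY}. As $G$ is closed, some $\Sigma$ isotopic to $F$ has $\area(\Sigma\cap G)\leq80k$. The same is immediate if the infimum of area is zero. In the cusped case, apply \refprop{Double} with $\calN$ disjoint from $G$.
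\end{proof}

\begin{lemma}\label{Lem:Weight}
There is a universal integer $A\geq2$ such that every essential surface with $\chi\geq-k$ is isotopic to one of weight at most $Ak$.
\end{lemma}

\begin{proof}
Take $S$ as in \reflem{Area}. Let $\{x_i\}$ be a maximal $\rho$-separated subset of $N$, and put $B_i=B(x_i,10\rho)$. Color these balls with a universal number $q$ of colors, so that balls of the same color are disjoint. Identify each $B_i$ with a Euclidean ball by the exponential map.

Fix a bump function $\beta$, supported in the ball of radius $9\rho$ and equal to $1$ on the ball of radius $3\rho$. For a universal $\eta>0$ and $|v|\leq\eta$, the map $x\mapsto x+\beta(x)v$ is a diffeomorphism isotopic to the identity. We choose $\eta$ so that, in the hyperbolic metric, it is $2$-bi-Lipschitz and moves points less than $\rho/q$.

Choose vectors $v_i$ independently and uniformly from the ball of radius $\eta$. Let $\phi_c$ apply the corresponding maps in all balls of color $c$, and put $\phi=\phi_q\circ\dots\circ\phi_1$. Every partial composition is $2^q$-bi-Lipschitz and moves points less than $\rho$.

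Let $\gamma_i$ be the part of the 1-skeleton in $B(x_i,\rho)$; it has length at most $2\rho D$. Write $\phi=\psi'\circ\phi_c\circ\psi$, where $c$ is the color of $B_i$. The maps $\psi,\psi'$ do not depend on $v_i$, and $\phi_c$ acts on $\psi(\gamma_i)$ as translation by $v_i$. Hence
\[ |\phi(\gamma_i)\cap S|=|(\psi(\gamma_i)+v_i)\cap S_i|,\qquad\text{where } S_i=(\psi')^{-1}(S)\cap B(x_i,3\rho). \]
The map $\psi(\gamma_i)\times S_i\to\RR^3$ given by $(x,y)\mapsto y-x$ has Euclidean Jacobian at most $1$. By the area formula, the integral of the right side over $v_i$ is at most the Euclidean length of $\psi(\gamma_i)$ times the Euclidean area of $S_i$. So its expected value is at most a universal multiple of $\area(S\cap B_i)$.

The $\gamma_i$ cover the 1-skeleton, and the $B_i$ lie in $G$ and overlap at most $q$ times. Thus the expected weight of $\phi^{-1}(S)$ is at most a universal multiple of $k$. Almost surely $\phi^{-1}(S)$ misses the vertices and is transverse to the edges, by Sard's theorem. Choose such a $\phi$ for which the weight is at most its expected value, and perturb to make the surface transverse to the triangles.
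\end{proof}

\section{Counting subsurfaces and labels}\label{Sec:Counting}

We now use minimality of weight to control the pieces of a surface in $N$, and the way they are joined through $U$.

\begin{assumption}\label{LeastWeight}
The surface $S$ is essential with $\chi(S)\geq-k$. It has least weight in its isotopy class and, subject to this, meets the triangles of $\calT$ in the least number of components. By \reflem{Weight}, $w(S)\leq Ak$.
\end{assumption}

\begin{lemma}\label{Lem:Normal}
The surface $S\cap N$ is normal in $\calT$, and $S$ meets each component of $U$ in a standard surface.
\end{lemma}

\begin{proof}
The usual normalization moves apply; see \cite[Section~3.3]{Matveev}. Since $N$ lies in the interior of $\Mbar$, each move is an isotopy across an edge or a replacement of a disk as in \reflem{Swap}, even along $\bdy N$. Each move reduces the complexity in Assumption~\ref{LeastWeight}, so $S\cap N$ is normal.

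Suppose $\Delta\subset U$ is a compressing disk for $S\cap U$. Then $\bdy\Delta$ bounds a disk in $S$ that does not lie in $U$. That disk contains a normal curve on $\bdy N$, so replacing it by $\Delta$ lowers the weight. Hence $S\cap U$ is incompressible. It is standard by \refthm{Tori} and \reflem{Collar}.
\end{proof}

The next lemma is the source of the exponent $k$.

\begin{lemma}\label{Lem:Components}
The surface $S\cap N$ has at most $k$ components.
\end{lemma}

\begin{proof}
Let $U^*$ consist of the cusp components of $U$, together with the solid tori in which $S$ has a component other than a disk. In such a solid torus the essential curves of $S$ are not meridians, by incompressibility. So all disks of $S\cap U^*$ are boundary parallel. Choose a collar of $\bdy N\cap U^*$ in $U^*$ that contains these disks and meets the other components of $S\cap U^*$ in vertical annuli.

Let $X$ be the union of $N$, this collar, and $U-U^*$. It is a compact core of the complement in $M$ of some disjoint simple closed geodesics, so its interior is hyperbolic. The surface $S\cap X$ is obtained from $S\cap N$ by attaching disks and collars, so it has the same number of components. Its boundary curves are essential on $\bdy X$. The remaining pieces of $S$ are not disks, so $\chi(S\cap X)\geq-k$. It suffices to show that every component of $S\cap X$ has $\chi<0$.

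A component with $\chi\geq0$ is not closed, since it would be a component of $S$. As $X$ is hyperbolic, it must be a boundary parallel annulus. Let $R\subset X$ be its product region. The annulus $R\cap\bdy X$ lies in the interior of $U^*$. By an isotopy supported near $R$, shrink $R$, with everything in it, into a thin neighborhood of that annulus. The only effect on $S\cap N$ is to delete $S\cap N\cap R$, which is non-empty. This lowers the weight, a contradiction.
\end{proof}

By \reflem{Labels}, the isotopy class of $S$ is determined by the normal surface $S\cap N$ and the labels on its essential boundary curves. There are at most $3^{w(S)}$ labellings. For large $k$ we need a better estimate.

\begin{lemma}\label{Lem:Words}
Given $S\cap N$, the labels are determined by a list of $8t$ non-negative integers with sum at most $w(S)$.
\end{lemma}

\begin{proof}
On each torus of $\bdy N$ that contains essential curves of $S$, these curves cut the torus into annuli, which we call \emph{gaps}. The normal arcs cut each triangle of $\bdy N$ into pieces. All but at most four of these are quadrilaterals between parallel arcs. Call a gap \emph{special} if it contains one of the exceptional pieces. There are at most $4t$ special gaps. Each of the tori under consideration has one, because it contains a vertex.

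Consider consecutive curves $\gamma,\gamma'$ separated by a gap that is not special. The gap contains no vertex, and hence no trivial curve of $S$. So it is a cycle of quadrilaterals, and contains a segment $e$ of an edge running from $\gamma$ to $\gamma'$.

The labels of $(\gamma,\gamma')$ are not $(\la,\lc)$ or $(\lc,\lb)$, since no curve labelled $\lc$ lies in a base. Suppose they are $(\la,\lb)$. Then the gap is the base of an annulus of $S\cap U$, and the product region contains no other part of $S$. In this region, $e$ and an arc of the annulus bound a disk. Isotoping $S$ across the disk lowers the weight by two, which is impossible.

It follows that the labels from one special gap to the next form a word $\lb^{i}\lc^{j}\la^{l}$. The length of this word is known from $S\cap N$, so it is determined by $i$ and $l$. List these pairs in an order depending only on $S\cap N$, and pad the list with zeros. The sum is at most the number of curves, which is at most $w(S)$.
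\end{proof}

\section{The number of surfaces in hyperbolic 3-manifolds}\label{Sec:Count}

\begin{theorem}\label{Thm:Main}
There is an integer $C$ with the following property. Let $M$ be an orientable hyperbolic 3-manifold of finite volume, closed or cusped, and let $k\geq1$. The number of isotopy classes of essential surfaces $S$ in $M$ with $\chi(S)\geq-k$ is at most
\[ \binom{\lceil C\vol(M)\rceil+k}{k}. \]
The surfaces may be closed or have boundary, and need not be connected or orientable.
\end{theorem}

\begin{proof}
Let $s$ be the number of classes, and represent each as in Assumption~\ref{LeastWeight}. A normal surface is determined by its numbers of intersections with the edges. So, by Lemmas~\ref{Lem:Labels} and~\ref{Lem:Normal}, these edge weights and the labels determine the class. We count them in two ways.

By \reflem{Words}, they are encoded by $9t$ non-negative integers with sum at most $2Ak$. Hence
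\begin{equation}\label{Eqn:Large}
s\leq\binom{9t+2Ak}{9t}.
\end{equation}

For the second count, call two edges adjacent if they lie in a common tetrahedron. Each edge has at most $5D$ neighbors. The edges that meet one component of $S\cap N$ form a connected set. By \reflem{Components}, there is a set of at most $k$ \emph{root} edges from which every edge meeting $S$ can be reached through edges meeting $S$. There are at most $\sum_{j\leq k}\binom tj\leq\binom{t+k}{k}$ choices of roots.

Starting from the roots, process the edges known to meet $S$ one at a time, asking of each neighbor whether it meets $S$. At most $5DAk$ answers determine the set of edges meeting $S$. The weights on these edges are positive with sum at most $Ak$, so there are at most $2^{Ak}$ choices for them. There are at most $3^{Ak}$ labellings. Therefore
\begin{equation}\label{Eqn:Small}
s\leq B^k\binom{t+k}{k},\qquad\text{where } B=(6\cdot2^{5D})^A.
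\end{equation}

Fix an integer $\lambda\geq\max\{19B,\,81eA\}$. We claim that $s\leq\binom{\lambda t+k}{k}$. If $k\leq18t$, this follows from \eqref{Eqn:Small}, because
\[ \binom{\lambda t+k}{k}\Big/\binom{t+k}{k}=\prod_{i=1}^k\frac{\lambda t+i}{t+i}\geq\Bigl(\frac{\lambda}{19}\Bigr)^k\geq B^k. \]
If $x=k/t>18$, use \eqref{Eqn:Large} and the inequalities $(a/b)^b\leq\binom ab\leq(ea/b)^b$:
\[ s\leq(eAx)^{9t}\leq\Bigl(\frac{\lambda x}{81}\Bigr)^{9t}\leq\Bigl(\frac{\lambda+x}{18}\Bigr)^{18t}\leq\binom{\lambda t+k}{18t}\leq\binom{\lambda t+k}{k}. \]
The last step holds because $18t\leq\min\{k,\lambda t\}$. Since $t\leq D\vol(M)$, we may take $C=\lambda D$.
\end{proof}

\section{Surfaces in link complements and Dehn fillings}\label{Sec:Links}

\begin{theorem}\label{Thm:Alternating}
Let $L$ have a prime alternating diagram with $n$ crossings and $\tau$ twist regions, and suppose $L$ is not a $(2,q)$-torus link. The number of isotopy classes of essential surfaces with $\chi\geq-k$ in the exterior of $L$ is at most
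\[ \binom{11C\tau+k}{k}\;\leq\;(11Cn+1)^k. \]
The same bound holds in every hyperbolic Dehn filling of the exterior.
\end{theorem}

\begin{proof}
The link is hyperbolic by Menasco~\cite{Menasco}. Its volume is at most $10v_3(\tau-1)<11\tau$, by the appendix of Agol and Thurston to~\cite{Lackenby}; here $v_3$ is the volume of a regular ideal tetrahedron. Volume decreases under Dehn filling~\cite{ThurstonNotes}. Apply \refthm{Main}.
\end{proof}

\begin{remark}
Some exclusion of torus links is necessary, and strings of bigons are also excluded in \cite[Section~2]{PT}. For even $q\geq4$, an essential annulus joins the two boundary tori of the $(2,q)$-torus link exterior. Twisting a fiber surface along it gives infinitely many essential surfaces of the same topological type, with different boundary slopes.
\end{remark}

To treat virtual links we allow boundary of higher genus.

\begin{corollary}\label{Cor:Geodesic}
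Let $X$ be a compact orientable 3-manifold. Suppose that removing its boundary tori leaves a finite-volume hyperbolic manifold with non-empty totally geodesic boundary. Then $X$ contains at most $\binom{\lceil2C\vol(X)\rceil+k}{k}$ isotopy classes of connected orientable essential surfaces with $\chi\geq-k$ whose boundary, if any, lies on the tori.
\end{corollary}

\begin{proof}
Double $X$ along its geodesic boundary. Folding gives a retraction of the double onto $X$. So each surface in question remains $\pi_1$-injective in the double. As it is two-sided with $\chi<0$, it is essential there.

An isotopy between two such surfaces in the double folds to a homotopy in $X$, which is an isotopy on the boundary. After an ambient isotopy, the homotopy is constant on the boundary. The surfaces are then isotopic in $X$ by \cite[Corollary~5.5]{Waldhausen}. Apply \refthm{Main} to the double.
\end{proof}

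Consider a weakly generalized alternating link in a thickened surface of positive genus, with a cellular diagram of $n$ crossings. Its exterior is hyperbolic, with geodesic boundary if the genus exceeds one~\cite[Theorem~1.1]{HP}. The exterior has a triangulation with $O(n)$ tetrahedra, so its volume is $O(n)$~\cite{ThurstonNotes}. Hence it contains at most $\binom{C'n+k}{k}$ connected orientable essential surfaces with $\chi\geq-k$ and boundary on the link, for a universal $C'$. The corresponding bound in~\cite{PT} has degree $800k^3+80k^2$ in $n$.

\section{Alternating links with many surfaces}\label{Sec:Lower}

We construct links $L_m$, for $m\geq2$, from two tangles. The first consists of two strands that cross once, together with a round circle about the crossing; it has five crossings. The second is a clasp with two crossings, in which one arc joins the two left endpoints and the other joins the two right endpoints.

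Arrange $m$ copies of the first tangle, followed by two copies of the second, around a circle. Join the right endpoints of each tangle to the left endpoints of the next, and choose the crossings to alternate. This is a diagram of $L_m$ with $5m+4$ crossings. The components are the round circles $C_1,\dots,C_m$, a circle $J$ running between the two clasps, and one further component $K$.

The diagram is connected, no region is adjacent to itself, and no two regions share more than one edge. So the diagram is prime. As $L_m$ has more than two components, it is hyperbolic~\cite{Menasco}. Let $X_m$ be its exterior.

In the $i$th tangle, one strand of $K$ passes over $C_i$ twice. The other passes under $C_i$ twice, and over the first strand in between. So $C_i$ bounds a disk that meets $L_m-C_i$ in just two points. These points are consecutive along $K$ and have opposite signs. Let $D_i\subset X_m$ be the resulting twice-punctured disk. The $D_i$ are disjoint.

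We will use the Thurston norm~\cite{ThurstonNorm}. A connected norm-minimizing surface with $\chi<0$ is incompressible, since compressing would lower the norm. In $X_m$, a connected two-sided incompressible surface with $\chi<0$ is essential, since $X_m$ is irreducible and its boundary consists of tori.

\begin{lemma}\label{Lem:LowerSmall}
For $1\leq k\leq m$, the manifold $X_m$ contains at least $\binom mk$ non-isotopic connected planar essential surfaces with $\chi=-k$.
\end{lemma}

\begin{proof}
Orient $K$, and orient each $D_i$ so that its first puncture is positive. Let $I\subset\{1,\dots,m\}$ have $k$ elements, and list the disks $D_i$, $i\in I$, in their order along $K$. Join the second puncture of each disk but the last to the first puncture of the next, by a tube along $K$. This gives a connected oriented planar surface $F_I$ with $\chi(F_I)=-k$. It meets $\bdy N(C_i)$ exactly when $i\in I$, so different sets $I$ give non-isotopic surfaces.

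Regard $F_I$ as a surface in the exterior $X'$ of $L_m-J$. Deleting $J$ leaves a connected sum, along $K$, of $m$ copies of the five-crossing diagram of the Whitehead link. So $X'$ contains $m$ disjoint Whitehead link exteriors, cut off by incompressible tori.

The class dual to $F_I$ takes the value $\pm1$ on the meridian of $C_i$ for $i\in I$. It is therefore non-zero on the $i$th Whitehead link exterior, and has norm at least $1$ there, since that manifold is hyperbolic. The Thurston norm is additive under cutting along incompressible tori \cite[Proposition~3.5]{EN}. Hence $F_I$ is norm-minimizing in $X'$. So it is incompressible in $X'$, and therefore in $X_m$.
\end{proof}

For large $k$ we use the following result of McMullen \cite[Proposition~6.1]{McMullen}. Suppose $X$ is a compact connected orientable 3-manifold whose boundary consists of tori, and $\phi\in H^1(X;\ZZ)$ is primitive with $b_1(\ker\phi)$ finite. Then $\phi$ is dual to a connected norm-minimizing surface.

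\begin{lemma}\label{Lem:LowerLarge}
For each $j\geq0$, the manifold $X_m$ contains at least $\binom{m+j}{m}$ non-isotopic connected orientable essential surfaces with $\chi\geq-(5m+4+2j)$.
\end{lemma}

\begin{proof}
Orient $L_m$. Let $\phi_0$ take the value $1$ on every meridian. By Seifert's algorithm, its norm is at most $5m+4$. Let $\phi_i$ take the value $1$ on the meridian of $C_i$ and $0$ on the others. It is dual to $\pm D_i$, so its norm is at most $1$. Consider the $\binom{m+j}{m}$ classes
\[ \phi=\phi_0+2\sum_{i=1}^m y_i\phi_i,\qquad y_i\in\ZZ_{\geq0},\quad\sum y_i\leq j. \]
They have norm at most $5m+4+2j$. They take the value $1$ on the meridian of $K$, so they are primitive and distinct up to sign. It remains to show that $b_1(\ker\phi)$ is finite.

If it is not, then $H_1(\ker\phi;\QQ)$ has a free summand as a module over $\QQ[z^{\pm1}]$. Setting $z=-1$ shows that the first homology of $X_m$, with rational coefficients twisted by $(-1)^\phi$, is non-zero. This homology is the $(-1)$-eigenspace of the deck transformation on the homology of the corresponding double cover.

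Since $\phi$ is odd on every meridian, the double branched cover of $L_m$ is obtained from this cover by filling along curves whose classes are fixed by the deck transformation. So the double branched cover has $b_1>0$. But the determinant of a connected alternating diagram is the number of spanning trees of its checkerboard graph, which is non-zero. This is a contradiction.
\end{proof}

\begin{theorem}\label{Thm:Lower}
For every $n\geq250$ there is a hyperbolic link, with a prime alternating diagram of at most $n$ crossings, whose exterior contains:
\begin{enumerate}
\item for every $k\geq1$, at least $\binom{\lfloor n/250\rfloor+k}{k}$ non-isotopic connected orientable essential surfaces with $\chi\geq-k$;
\item for every $1\leq k\leq n/6$, at least $(n/6k)^k$ non-isotopic connected planar essential surfaces with $\chi=-k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $L_m$ with $m=\lfloor(n-4)/5\rfloor$. Then $m\geq n/6$, so (2) follows from \reflem{LowerSmall}.

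For (1), put $p=\lfloor n/250\rfloor\leq m/40$ and $x=k/m$. The function $p\mapsto(e(1+k/p))^p$ is increasing, so
\begin{equation}\label{Eqn:Target}
\binom{p+k}{k}\leq\bigl(e(1+40x)\bigr)^{m/40}.
\end{equation}
If $x\leq1/2$, then \reflem{LowerSmall} gives $\binom mk\geq\binom{p+k}{k}$ surfaces. If $1/2<x\leq20$, it gives $\binom{m}{\lfloor m/2\rfloor}\geq2^{m/2}$ surfaces, while the right side of \eqref{Eqn:Target} is less than $2^{12m/40}$.

If $x>20$, apply \reflem{LowerLarge} with $j=\lfloor(k-6m)/2\rfloor$. Then $m+j\geq k/4$, so there are at least $(x/4)^m$ surfaces. This exceeds the right side of \eqref{Eqn:Target}.
\end{proof}

\section{Appendix: Proof of \refprop{Double}}\label{Sec:Appendix}

Write $Q=M_+\cup M_-$ with $M_+=\Mbar$, and write $F=S_+\cup S_-$ with $S_+=S$. Let $T=\bdy\Mbar$, and choose a bicollar $T\times[-1,1]\subset\calN$. For $|s|<1$, the tori $T_s=T\times\{s\}$ split $Q$ into $M_+^s$ and $M_-^s$. We identify these with $M_\pm$ by stretching the collar. The manifold $Q$ is irreducible and the tori $T_s$ are $\pi_1$-injective.

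The surface $F$ is incompressible. To see this, take a compressing disk that meets $T$ in the fewest arcs, and then in the fewest circles. A circle of intersection bounds a disk on $T$, which misses $F$ because the curves of $\bdy S$ are essential. So there are no circles. If there were an outermost arc, boundary incompressibility of $S_\pm$ would let us isotope the boundary of the disk in $F$ to meet $T$ fewer times. Thus the disk lies in one half, a contradiction.

Let $\Sigma$ be any surface isotopic to $F$. Call a level $s$ \emph{regular} if $\Sigma$ is transverse to $T_s$. We will define surfaces $\Psi_\pm(\Sigma,s)\subset M_\pm$, and show that they remain isotopic to $S_\pm$ as $\Sigma$ and $s$ vary.

\smallskip\noindent\emph{Step 1: Removing trivial curves.}
A curve of $\Sigma\cap T_s$ bounds a disk in $\Sigma$ if and only if it bounds one in $T_s$. Call such a curve \emph{trivial}. Let $E\subset\Sigma$ be a union of disjoint disks that contains all trivial curves, with $\bdy E\cap T_s=\emptyset$. A \emph{cleaning} of $\Sigma$ at level $s$ is an embedded surface obtained by replacing such an $E$ with disks disjoint from $T_s$. It is isotopic to $\Sigma$ by \reflem{Swap}, and it meets $M_\pm^s$ in incompressible surfaces.

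Repeatedly replacing disks of $\Sigma$ by copies of innermost disks on $T_s$ produces a cleaning contained in $\Sigma\cup\calN$. For this cleaning, $E$ is a small neighborhood of the maximal disks of $\Sigma$ bounded by trivial curves. Any other cleaning differs from it by replacing disks disjoint from $T_s$. By \reflem{Swap}, applied in $M_\pm^s$, all cleanings are therefore isotopic by isotopies fixing $T_s$. The same procedure applied to $T_s\cup T_{s'}$ gives a surface that is a cleaning at both levels.

\smallskip\noindent\emph{Step 2: Definition of $\Psi_\pm$.}
Replace $\Sigma$ by a cleaning at level $s$. Each component of $\Sigma\cap M_\pm^s$ now has $\chi<0$ or is a boundary parallel annulus. Call a collar $P$ of $T_s$ in $M_-^s$ \emph{admissible} if $\Sigma\cap P$ is a union of properly embedded annuli with essential boundary curves, and includes all annulus components of $\Sigma\cap M_-^s$.

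Admissible collars exist. Indeed, the product regions of the annulus components contain only annuli, by \refthm{Tori} and the paragraph following it. So we may take a regular neighborhood of the union of $T_s$ and these regions.

Let $\Psi_+(\Sigma,s)$ be the union of the components of $\Sigma\cap(M_+^s\cup P)$ with $\chi<0$. We view it in $M_+$ by a homeomorphism $M_+^s\cup P\to M_+$ that shrinks the collar and is the identity on $M_+-\calN$. Define $\Psi_-(\Sigma,s)$ symmetrically.

The isotopy class of $\Psi_+(\Sigma,s)$ does not depend on $P$. The annuli of $\Sigma\cap P$ that miss $T_s$ are discarded, and the others form a standard surface. Among these, the ones with both ends on $T_s$ are exactly the annulus components of $\Sigma\cap M_-^s$. Their bases do not depend on $P$: an annulus parallel to both complementary annuli of a boundary torus would make $M_-$ a solid torus. So \reflem{Labels} applies. By Step~1, the class does not depend on the cleaning either.

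\smallskip\noindent\emph{Step 3: Changing the level.}
Suppose $\Psi_\pm(\Sigma,s)$ is isotopic to $S_\pm$ for both signs. We show that the same holds at any other regular level $s'$. By symmetry, assume $T_{s'}\subset M_-^s$, and let $R$ be the product region between the two levels. Clean $\Sigma$ at both levels. By \refthm{Tori}, each component of $\Sigma\cap R$ is an annulus or is one-sided.

Let $P\subset M_+^s$ be an admissible collar used to define $\Psi_-(\Sigma,s)$. Then $P\cup R$ is a collar of the boundary of $M_-^s\cup P$. The essential surface $\Psi_-(\Sigma,s)$ meets this collar in an incompressible surface. A one-sided component of $\Sigma\cap R$ would lie in a one-sided component of that surface, contrary to \reflem{Collar}. So $\Sigma\cap R$ consists of annuli.

It follows that $R\cup P$ is an admissible collar of $T_{s'}$ in $M_+^{s'}$. To check this, note that an annulus component of $\Sigma\cap M_+^{s'}$ is a union of annuli in $R$ and annulus components of $\Sigma\cap M_+^s$. It therefore lies in $R\cup P$. Since
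\[ M_-^{s'}\cup(R\cup P)=M_-^s\cup P, \]
the surfaces $\Psi_-(\Sigma,s')$ and $\Psi_-(\Sigma,s)$ agree.

In the same way, if $P'\subset M_-^{s'}$ is admissible at level $s'$, then $R\cup P'$ is admissible at level $s$. So $\Psi_+(\Sigma,s')$ and $\Psi_+(\Sigma,s)$ agree.

\smallskip\noindent\emph{Step 4: Conclusion.}
Let $\Sigma_u$, for $0\leq u\leq1$, be an isotopy from $F$ to the given surface $\Sigma$. Call $u$ \emph{good} if both $\Psi_\pm(\Sigma_u,s)$ are isotopic to $S_\pm$ at some regular level $s$. By Step~3, this then holds at every regular level.

Each $\Sigma_u$ has a regular level $s$, by Sard's theorem. That level stays regular for nearby parameters, and the nearby surfaces are isotopic to $\Sigma_u$ by isotopies preserving $T_s$. So being good is a locally constant condition. The parameter $0$ is good, since $\Psi_\pm(F,0)=S_\pm$. Hence $1$ is good.

Finally, use a cleaning of $\Sigma$ contained in $\Sigma\cup\calN$. Then $\Psi_+(\Sigma,s)$ is isotopic to $S$ and is contained in $\Sigma\cup\calN$. \qed

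\end{document}
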